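\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcounter{claim}
\renewcommand{\theclaim}{\Alph{claim}}
\newenvironment{claim}{\refstepcounter{claim}%
\par\medskip\noindent{\it Claim~\theclaim.~}\rm}{\par\medskip}
\newenvironment{subproof}{\par\noindent{\sl Proof of Claim~\theclaim.~}}%
{$\,\triangleleft$\par\bigskip}

\newcommand{\prob}[1]{\mathsf{P}[#1]}
\newcommand{\mean}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Canonization of any graph after a sublinear number of random edge flips}
\author{Claude}
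\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Flip each vertex pair of an arbitrary $n$-vertex graph independently with probability $1/(nL)$.
  We show that the resulting graph can be canonized in expected time $n^{O(1)}2^{(\log L)^{O(1)}}$.
  This is polynomial even if only about $n/2^{(\log n)^\delta}$ pairs are flipped, for a constant $\delta>0$.
  The previous bound, due to Anastos, Kwan, and Moore, requires $\Omega(n)$ flips and holds with high
  probability rather than in expectation. A polynomial bound for $n^{1-\varepsilon}$ flips would place
  graph isomorphism in ZPP. One step of our proof resembles the method of Verbitsky and Zhukovskii, who separate
  the vertices of a random graph by iterated matrix-vector multiplications.
\end{abstract}

\section{Introduction}\label{s:intro}

A \emph{canonization algorithm} transforms every graph on the vertex set $[n]=\{1,\ldots,n\}$ into an
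isomorphic graph on $[n]$, producing equal outputs on isomorphic inputs.
For graphs $G$ and $G'$ on $[n]$, let $G\oplus G'$ be the graph whose edge set is the symmetric
difference $E(G)\sd E(G')$. We write $N(v)$ for the neighborhood of a vertex $v$, and all logarithms are binary.

If $G(n,p)$ is the binomial random graph, then $G_0\oplus G(n,p)$ is obtained from $G_0$
by flipping each vertex pair independently with probability $p$.
The \emph{smoothed complexity} of an algorithm, in the sense of Spielman and Teng \cite{ST}, is its expected running
time on this input, maximized over all $G_0$. How small can $p$ be for canonization to have polynomial
smoothed complexity? Our main result shows that $p$ can be taken well below $1/n$, and that
the dependence of the running time on $p$ is tied to the worst-case complexity of graph isomorphism.

\begin{theorem}\label{thm:main}\hfill
  \begin{enumerate}[\bf 1.]
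  \item
    There are a constant $c$ and a deterministic canonization algorithm with the following property.
    For every graph $G_0$ on $[n]$, every $L\ge2$, and every $p$ with $1/(nL)\le p\le1/2$,
    its expected running time on $G_0\oplus G(n,p)$ is $O\big(n^c\,2^{(\log L)^c}\big)$.
  \item
    Let $2\le L\le n$ be an integer. Suppose that a canonization algorithm has expected running time at most $\tau(n,L)$
    on $G_0\oplus G(n,1/(nL))$ for every $G_0$. Then isomorphism of any two graphs with at most $L/2$ vertices
    is decidable by a zero-error randomized algorithm in expected time $4\tau(n,L)+n^{O(1)}$.
  \end{enumerate}
\end{theorem}

By Part 2, the quasipolynomial dependence on $L$ in Part 1 cannot be replaced by a smaller growth rate
without improving on Babai's quasipolynomial bound \cite{Babai16} for arbitrary graphs.
In particular, polynomial smoothed complexity at $p=n^{-1-\varepsilon}$, for any fixed $\varepsilon>0$,
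would place graph isomorphism in ZPP.

To describe the algorithm, recall that a partition of $[n]$ into \emph{classes} is \emph{equitable} for $G$ if
the number of neighbors that a vertex has in each class depends only on the class of this vertex.
\emph{Color refinement} turns any partition into its coarsest equitable refinement by repeatedly splitting
the classes according to these numbers. For a class $C$ of an equitable partition,
let $M_C$ be the union of all classes $C'$ in which a vertex of $C$ has more than $|C'|/2$ neighbors.
The \emph{disparity graph} $D$ is defined by
\begin{equation}\label{eq:D}
  N_D(x)=N(x)\sd M_C\quad\text{for }x\in C.
\end{equation}
The condition $C'\subseteq M_C$ says that more than half of the pairs in $C\times C'$ are adjacent, so it
is symmetric in $C$ and $C'$. Thus, $D$ is an undirected graph, possibly with loops.
The partition is equitable also for $D$, and every vertex is $D$-adjacent to at most half of each class.

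\medskip

\noindent\textsc{Algorithm S}

\smallskip

\noindent\textsc{Input:} a graph $G$ on $[n]$. The initial partition has a single class.
\begin{enumerate}
\item
  Make the partition equitable by color refinement, and form $D$.
\item
  For each vertex, count the vertices of each class at each distance from it in $D$, and split the classes
  according to these counts. If some class splits, return to Step~1.
\item
  Canonize each connected component of $D$, regarding the classes as vertex colors
  (see Lemma \ref{lem:small}).
\item
  Sort the components by their canonical forms, number the vertices in the resulting order,
  and output the relabeled $G$.
\end{enumerate}

Whenever a class splits, its parts are ordered lexicographically by the counts, so the order of the classes is
isomorphism invariant. Define the \emph{width} of $G$ as the largest number of vertices in
the intersection of a class and a component of $D$ at the beginning of Step~3.
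On a graph of width $w$, the algorithm takes time $n^{O(1)}2^{(\log w)^{O(1)}}$.
Our main task is therefore to bound the width.

\begin{theorem}\label{thm:width}
  Let $n$ be sufficiently large, $L\ge\log^2n$, and $1/(nL)\le p\le1/2$.
  For every graph $G_0$ on $[n]$, the width of $G_0\oplus G(n,p)$ is $2^{O(\log^4L)}$
  with probability at least $1-2^{-L/6}$. The implied constant is absolute.
\end{theorem}

The failure probability here is small enough to absorb the worst-case running time, and this is why we obtain bounds in expectation.

\begin{corollary}\label{cor:poly}
  There is a constant $\delta>0$ such that Algorithm S takes polynomial expected time
  \begin{enumerate}[\bf 1.]
  \item
    on $G_0\oplus G(n,p)$, for every $G_0$ and all $n^{-1}2^{-(\log n)^\delta}\le p\le1/2$;
  \item
    on $G(n,p)$, for all $p\le1/2$.
  \end{enumerate}
\end{corollary}

The probabilistic study of canonization goes back to Babai, Erd\H{o}s, and Selkow \cite{BES}
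and to Babai and Ku\v{c}era \cite{BK}, who achieved linear expected time on $G(n,1/2)$.
Polynomial time with high probability is now known for $G(n,p)$ at all densities; see \cite{LM,AKM,VZ25}.
Smoothed analysis of the problem was begun by Gaudio, R\'acz, and Sridhar \cite{GRS},
under a sparsity assumption on $G_0$.

The closest earlier work is that of Anastos, Kwan, and Moore \cite{AKM}, who allow an arbitrary $G_0$.
They prove that, with high probability, color refinement suffices for $p\ge(1+\varepsilon)\ln n/n$, and that a
polynomial-time combinatorial algorithm suffices for $p\ge100/n$. To our knowledge, the range below $100/n$
has remained open. It differs from the range above in a basic way: when $p=o(1/n)$, almost all vertices are
untouched by the perturbation, and hard subgraphs can survive intact. An obstruction of this kind is noted in \cite{AKM},
and Part 2 of Theorem \ref{thm:main} is a simple form of it. We take from \cite{AKM} the use of the disparity graph and
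the idea of exploring it layer by layer, with an anti-concentration bound at each layer. The algorithm in \cite{AKM}
depends on the components being small. Our components may be very large, and we
bound their color classes instead. Step~3 then relies on Babai's group-theoretic algorithms \cite{Babai16,Babai19}.
The proof of Theorem \ref{thm:width} uses no group theory.

Our way of separating vertices resembles that of Verbitsky and Zhukovskii \cite{VZ}. They show that the walk counts
$A\one$, $A^2\one$, $A^3\one$, where $A$ is the adjacency matrix, individualize the vertices of $G(n,1/2)$.
They expose the graph in stages, so that the earlier counts are fixed and the next count is a linear form in the
remaining randomness. Like them, we expose in stages, but we multiply modulo 2, which removes the distinction between inserting and deleting
an edge, and we multiply $A$ by indicator vectors of level sets of the earlier products. The second difference gives us many
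independent equations from a very sparse perturbation. Parity counts of a similar kind were used to order the
vertices of $G(n,1/2)$ by Hella, Kolaitis, and Luosto~\cite{HKL}.

\paragraph{Outline of proofs.}
Section \ref{s:width} proves Theorem \ref{thm:width}, and Section \ref{s:canon} derives Theorem \ref{thm:main} and
Corollary \ref{cor:poly}.

The main step is Lemma \ref{lem:main}. It says that large disjoint vertex sets are very unlikely to have the same
number of vertices in each class. We give each vertex a \emph{signature} of $L$ bits, one for each matrix-vector multiplication.
Among the random flips we find \emph{switches}, that is, pairs of edges whose ends can be exchanged.
A suitably placed switch changes one bit of the signature at two vertices and leaves all earlier bits of all vertices
unchanged, whatever $G_0$ is. To place a switch for the $i$-th bit, we need to control only about $\log i$ bits of
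four vertices. The recursion is therefore shallow, and it uses only $O(\log^2L)$ flips.

A first application of the lemma bounds the degrees in $D$. Now suppose that a large class meets a large component.
Then $D$ contains many disjoint balls that have the same number of vertices of each class in each layer.
If the balls have a large layer, we apply the lemma again. Otherwise they have many layers, and each layer imposes a parity
condition. One obstacle is that $D$ depends on the final partition, and so on all of the randomness.
We overcome it by guessing the sets $M_C$ for the classes in one ball. The same guess works for all the balls, and
its cost is negligible when there are enough of them.

\section{The width of a perturbed graph}\label{s:width}

\subsection{Probability preliminaries}

\begin{lemma}\label{lem:basic}\hfill
  \begin{enumerate}[\bf 1.]
  \item
    Let $p_1+\cdots+p_k\le p\le1/2$. Then $G(n,p)$ is distributed as $R_1\oplus\cdots\oplus R_k\oplus R'$,
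    where the summands are independent random graphs and $R_i$ is distributed as $G(n,p_i)$.
  \item
    If $X\sim\mathrm{Bin}(m,q)$ and $mq\le1/2$, then $X$ has each of the two parities with probability at least $mq/2$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The quantity $1-2p$ is multiplicative under the operation $\oplus$ on independent binomial random graphs.
  Since $\prod_i(1-2p_i)\ge1-2p$, we can take $R'=G(n,p')$ for a suitable $p'\le1/2$.
  For Part 2, we have $\prob{X=0}\ge1/2$ and $\prob{X=1}=mq(1-q)^{m-1}\ge mq/2$.
\end{proof}

By Part 1, we can decrease $p$ by conditioning on a part of the perturbation and including it in $G_0$.
It is thus enough to prove Theorem \ref{thm:width} when
$$
L=2^\ell\ge\log^2n\quad\text{and}\quad p=\frac1{nL}
$$
for an integer $\ell$. We assume this throughout the section. Since $n$ is large, we have $L\ge16$ and $\ell+1\le L/2$.

\subsection{Signatures}

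Let $\sigma_1$ be the empty word. For each $m\ge1$, let the words $\sigma_i$ with $2^{m-1}<i\le2^m$
run through all binary words of length $m$ that end with 1. Thus,
$$
|\sigma_i|=\lceil\log i\rceil<i.
$$
For $i\ge2$, let $\sigma_i^*$ be obtained from $\sigma_i$ by changing the last letter to 0.

For a graph $G$ with adjacency matrix $A$, we recursively define sets $\Gamma_i\subseteq[n]$ and vectors
$\chi_i\in\{0,1\}^n$ by
$$
\Gamma_i=\{v:\chi_1(v)\ldots\chi_{|\sigma_i|}(v)=\sigma_i\}\quad\text{and}\quad
\chi_i=A\one_{\Gamma_i}\bmod2,
$$
where $\one_\Gamma$ is the indicator vector of $\Gamma$. The word $\chi_1(v)\ldots\chi_L(v)$ is the
\emph{signature} of $v$. For example, $\Gamma_1=[n]$, and the first two bits of the signature are the parities of the numbers of
walks of lengths 1 and 2 from $v$. Induction on $i$ shows that $\chi_i$ is constant on the classes of any equitable partition.

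We call sets $X_0,\ldots,X_t$ \emph{balanced} in $G$ if $G$ has an equitable partition in which every class $C$
satisfies $|C\cap X_0|=\cdots=|C\cap X_t|$.

\begin{lemma}\label{lem:main}
  There is an integer $b=2^{O(\ell^3)}$, with $b\ge L^2$, for which the following holds.
  Let $S,X_0,\ldots,X_t\subseteq[n]$, where $X_0,\ldots,X_t$ are pairwise disjoint,
  $|X_h\setminus S|\ge b$ for $1\le h\le t$, and $|S|+tb\le n/2$.
  Let $G$ be obtained from a fixed graph by flipping each pair with both vertices outside $S$
  independently with probability $p$.
  Then $X_0,\ldots,X_t$ are balanced in $G$ with probability at most $2^{-tL/5}$.
\end{lemma}

\begin{proof}
For $X\subseteq[n]$ and $L/2<j\le L$, set
$$
\rho_j(X)=\sum_{x\in X}\chi_{\ell+1}(x)\chi_j(x)\bmod2.
$$
If the sets are balanced, then
\begin{equation}\label{eq:rho}
  \rho_j(X_h)=\rho_j(X_0)\quad\text{for all }1\le h\le t\text{ and }L/2<j\le L.
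\end{equation}
We will bound the probability of these $tL/2$ equalities.
By Lemma \ref{lem:basic}, the perturbation can be written as $R_1\oplus\cdots\oplus R_L\oplus R'$,
where the summands are independent random graphs on $[n]\setminus S$ and each $R_i$ has edge probability $q=1/(nL^2)$.
We fix $R'$.

\paragraph*{Switches.}
We maintain a set of \emph{used} vertices, which contains $S$ and will never have more than $n/2$ elements.
Let $v\notin S$ be a used vertex and $2\le i\le L$. To \emph{attach a switch of index $i$ to $v$}, we proceed as follows.
Take the least unused vertex $a$ and declare it used. Let $U$ be the set of vertices that are still unused.
Examine the pairs in $\{v,a\}\times U$ and reveal only whether $v$ and $a$ each have exactly one $R_i$-neighbor in $U$,
with the two neighbors distinct. If not, the attempt fails. If so, reveal the \emph{set} $\{y,z\}$
of these two neighbors, where $y<z$, and declare $y$ and $z$ used.

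We call $(v,a,y,z)$ a \emph{switch} with \emph{owner} $v$ and \emph{partner} $a$. The graph $R_i$ contains exactly one of the
matchings $\{vy,az\}$ and $\{vz,ay\}$. This binary choice, which is not yet revealed, is the \emph{coin} of the switch.
If the pairs in $\{v,a\}\times U$ have not been examined in $R_i$ before, then the coin is fair, and the attempt succeeds with probability
\begin{equation}\label{eq:attempt}
  |U|(|U|-1)\,q^2(1-q)^{2|U|-2}\ge L^{-5}.
\end{equation}

\paragraph*{Devices.}
A \emph{task} for a vertex is a non-empty binary word that we would like to be a prefix of its signature.
To \emph{assign} a task $\tau$ to $v$, we do the following for each $i=2,\ldots,|\tau|$.
We attach a switch $(v,a,y,z)$ of index $i$ to $v$. We then recursively assign the prefix of $\tau$ of length $|\sigma_i|$
to $a$, the task $\sigma_i$ to $y$, and the task $\sigma_i^*$ to $z$.
The new tasks are shorter than $\tau$, so the recursion terminates.
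Let $T_k$ be the number of vertices involved when $|\tau|=k$ and no attempt fails. Then $T_1=1$ and
$T_k\le1+3kT_{\lceil\log k\rceil}$ for $k\ge2$, which gives $T_k=O(k^2)$ by induction. Set
$$
T=4T_{\ell+1}=O(\ell^2)\quad\text{and}\quad b=L^{10T}.
$$

For each pair $(h,j)$ in \eqref{eq:rho}, choose $L^{9T}$ vertices in $X_h\setminus S$, called the \emph{roots of type $(h,j)$}.
We choose all roots distinct and declare them used at the outset. We process the roots one after another.
To a root $x$ of type $(h,j)$ we attach a switch $(x,a,y,z)$ of index $j$, and we assign the tasks
$$
0^\ell1,\quad0^{\ell+1},\quad\sigma_j,\quad\sigma_j^*
$$
to $x,a,y,z$ respectively. The resulting collection of switches and tasks is the \emph{device} of $x$.
If any attempt fails, we abandon the device and pass to the next root. Otherwise the device is \emph{complete}.

A device has at most $T$ vertices and at most $T$ switches, and different devices are vertex-disjoint.
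Hence at most $|S|+tTL^{9T+1}/2\le|S|+tb\le n/2$ vertices are ever used.
Each vertex of a complete device has exactly one task, and each switch $(v,a,y,z)$ of index $i$ in such a device has the following properties.
\begin{enumerate}
\item[(P1)]
  The tasks of $v$ and $a$ have a common prefix of length $|\sigma_i|$. The tasks of $y$ and $z$ are $\sigma_i$ and $\sigma_i^*$.
\item[(P2)]
  The task of $a$ has length less than $i$.
\end{enumerate}
For the switch of index $j$ at the root, these hold because $|\sigma_j|=\ell$ and $\ell+1<j$.

A partner in an attempt of index $i$ later owns only switches of smaller indices. So a vertex acts as the owner or the partner in at most one attempt of any
given index. Moreover, an examined pair always joins the owner or the partner to a vertex that is unused at that moment.
It follows that no pair is examined twice in the same $R_i$. Thus, \eqref{eq:attempt} applies to every attempt, conditionally on
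the previous ones, and the coins are independent fair bits, conditionally on the outcome of the whole construction.

\paragraph*{Exposure in stages.}
Expose everything except $R_1$ and the coins of the complete devices, and call these devices \emph{alive}.
In stage 1, expose $R_1$. In stage $i=2,\ldots,L$, expose the remaining coins of index $i$.
At the end of stage $i$, an alive device \emph{dies} if one of its vertices $v$ has a task whose $i$-th letter exists and differs
from $\chi_i(v)$. We then expose all remaining coins of that device.
This rule makes sense by the following claim, where $e_v$ denotes a standard basis vector.

\begin{claim}\label{cl:linear}
  The vector $\chi_i$ is determined by the exposure in stages $1,\ldots,i$. More precisely, consider a switch $(v,a,y,z)$
  of index $i'\ge i$ whose coin is hidden at the beginning of stage $i$. Turning this coin over
  adds $e_v+e_a$ to $\chi_i$ if $i'=i$, and does not change $\chi_i$ if $i'>i$.
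\end{claim}

\begin{subproof}
  We use induction on $i$. Let $m=|\sigma_i|$. Since $m<i$, the set $\Gamma=\Gamma_i$ is determined before stage $i$.
  Turning the coin over flips the four pairs in $\{v,a\}\times\{y,z\}$. Modulo 2, it therefore adds to $A\one_\Gamma$ the vector
  $$
  \big(\one_\Gamma(y)+\one_\Gamma(z)\big)(e_v+e_a)+\big(\one_\Gamma(v)+\one_\Gamma(a)\big)(e_y+e_z).
  $$
  The device is alive, and $m\le|\sigma_{i'}|$, so the first $m$ signature bits of the four vertices agree with their tasks.
  By (P1), $v$ and $a$ share these bits, and the second term vanishes.
  If $m<|\sigma_{i'}|$, then $y$ and $z$ share these bits too, and the first term vanishes.
  If $m=|\sigma_{i'}|$, then $z\notin\Gamma$, because $\sigma_i$ ends with 1 and $\sigma_{i'}^*$ ends with 0.
  In this case $y\in\Gamma$ if and only if $i'=i$.
\end{subproof}

\begin{claim}\label{cl:alive}
  The set of roots whose devices are alive after stage $\ell+1$ stochastically dominates a random set
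  that contains each root independently with probability $L^{-9T}$.
\end{claim}

\begin{subproof}
  By \eqref{eq:attempt}, each device is complete with probability at least $L^{-5T}$, whatever happened to the earlier devices.

  Let $W$ be the set of vertices unused at the end of the construction, so that $|W|\ge n/2$.
  In stage 1, expose last the pairs between $W$ and the vertices of the complete devices.
  For each such vertex $v$, the bit $\chi_1(v)$ is then determined by the parity of the number of $R_1$-neighbors of $v$ in $W$.
  These parities are independent, and by Lemma \ref{lem:basic} each has the required value with probability at least $nq/4\ge L^{-3}$.
  So the complete devices survive stage 1 independently, each with probability at least $L^{-3T}$.

  Let $2\le i\le\ell+1$. In an alive device, each vertex whose task has length at least $i$ owns one switch of index $i$.
  By (P2), it is not a partner in a switch of index $i$. Claim \ref{cl:linear} shows that the $i$-th signature bits of all these vertices are
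  independent and uniform, conditionally on the previous stages. So the devices survive stage $i$ independently with probability $2^{-t_i}$,
  where $t_i$ is the number of switches of index $i$ in a device. This number is the same for all devices, and $\sum_it_i\le T$.
  Finally, $L^{-5T}L^{-3T}2^{-T}\ge L^{-9T}$.
\end{subproof}

No device dies after stage $\ell+1$. Call a pair $(h,j)$ \emph{served} if some root of type $(h,j)$ has a device that
is alive at that time, and let $Z$ be the number of served pairs.
Let $(x,a,y,z)$ be the switch of index $j$ at such a root. By Claim \ref{cl:linear}, turning its coin over changes $\chi_j$ exactly at $x$ and $a$.
Since $\chi_{\ell+1}(x)=1$ and $\chi_{\ell+1}(a)=0$, it changes $\rho_j(X_h)$ and leaves $\rho_j(X_{h'})$ unchanged for all $h'\ne h$, including $h'=0$.
Hence, conditionally on the stages before $j$, the equalities \eqref{eq:rho} for the served pairs $(h,j)$
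are independent events of probability $1/2$.

Thus, \eqref{eq:rho} has probability at most $\mean\,2^{-Z}$. In the product distribution of Claim \ref{cl:alive},
the pairs are served independently, each with probability at least $1-1/e>1/2$. We conclude that
$\mean\,2^{-Z}\le(3/4)^{tL/2}\le2^{-tL/5}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:width}}

Let $G=G_0\oplus R$, where $R=G(n,p)$. With $b$ from Lemma \ref{lem:main}, set
$$
s=3b^2,\qquad t=4bs,\qquad H=(t+1)\,s^{2\ell+3}=2^{O(\ell^4)}.
$$
If $H\ge n/2$, the theorem is trivial. So we assume that $H<n/2$, and in particular that $(t+1)s+tb\le n/2$.

From now on, the classes and the graph $D$ are those at the beginning of Step 3 of Algorithm S, and distances are measured in $D$.
Let $C_x$ denote the class of a vertex $x$. Because Step 2 no longer splits any class, the number $n_j(C,C')$ of vertices of $C'$
at distance $j$ from a vertex of $C$ is well defined. Double counting gives
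\begin{equation}\label{eq:double}
  |C|\,n_j(C,C')=|C'|\,n_j(C',C).
\end{equation}

\begin{claim}\label{cl:degree}
  With probability at least $1-n^22^{-L/5}-nL^{-L}$, all degrees in $D$ are at most $2b$ and all degrees in $R$ are at most $b$.
\end{claim}

\begin{subproof}
  A given vertex has at least $L$ neighbors in $R$ with probability at most $(np)^L=L^{-L}$, and $L\le b$.

  Fix distinct vertices $u,v$, and expose all pairs meeting $S=\{u,v\}$. This determines
  $X_1=N(u)\setminus N(v)$ and $X_0=N(v)\setminus N(u)$. If $u$ and $v$ belong to the same class, then $X_0$ and $X_1$ are balanced.
  If also $|X_1|>b$, then $|X_1\setminus S|\ge b$, and by Lemma \ref{lem:main} this happens with probability at most $2^{-L/5}$.
  So, except with probability $n^22^{-L/5}$, any two vertices $u,v$ of the same class satisfy $|N(u)\sd N(v)|\le2b$.

  By \eqref{eq:D}, such vertices satisfy $N_D(u)\sd N_D(v)=N(u)\sd N(v)$. They also have equal degrees in $D$, and therefore
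  $|N_D(u)\setminus N_D(v)|\le b$. Each $D$-neighbor of $u$ is $D$-adjacent to at most half of $C_u$.
  Averaging over $v\in C_u$, we obtain $|N_D(u)|/2\le b$.
\end{subproof}

Suppose that the degree bounds of Claim \ref{cl:degree} hold but the width exceeds $H$. We will show that this event is very unlikely.
There is a class $C$ with $|C|>H$ that meets a component with more than $H\ge bL^2$ vertices.
For $u\in C$, let the \emph{$j$-th layer} $X^j(u)$ be the set of vertices at distance $j$ from $u$.
Its size does not depend on $u\in C$. One of the following two cases occurs.
\begin{description}
\item[Fast growth.]
  Some layer $X^j(u)$ with $1\le j\le L^2$ has at least $b$ vertices. Let $k$ be the least such $j$.
\item[Slow growth.]
  All layers $X^j(u)$ with $1\le j\le L^2$ have fewer than $b$ vertices. They are all non-empty, since the component
  has more than $bL^2$ vertices. Let $k=L^2$.
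\end{description}
Let $B(u)$ be the ball of radius $k$ around $u$. In both cases $|B(u)|\le bL^2+2b^2\le s$.
All balls $B(u)$ with $u\in C$ meet the same classes.

\begin{claim}\label{cl:balls}
  Every class meeting $B(u)$ has more than $4b$ vertices. There are $u_0,\ldots,u_t\in C$ whose balls are pairwise disjoint.
\end{claim}

\begin{subproof}
  Let $w\in B(u)$, and let $u=x_0,x_1,\ldots,x_m=w$ be a shortest path. Suppose that $i<i'\le m$ and $i'-i\le(k-i)/2$.
  The ball of radius $i'-i$ around $x_{i'}$ is then contained in $B(u)$, so \eqref{eq:double} gives
  $|C_{x_i}|\le s\,|C_{x_{i'}}|$. The same inequality holds for $i'=i+1$, since the degrees in $D$ are at most $2b\le s$.
  A move of the first kind can reduce $k-i$ to $\lceil(k-i)/2\rceil$. As $k\le2^{2\ell}$, we can get from $i=0$ to $i=m$
  by at most $2\ell$ moves of the first kind and one move of the second kind. Hence
  $$
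  |C|\le s^{2\ell+1}|C_w|.
  $$
  This gives $|C_w|>s^2>4b$. By \eqref{eq:double}, the number of $u'\in C$ with $w\in B(u')$ equals
  $$
  \sum_{j\le k}n_j(C_w,C)=\frac{|C|}{|C_w|}\sum_{j\le k}n_j(C,C_w)\le s^{2\ell+2}.
  $$
  So each ball meets at most $s^{2\ell+3}$ balls, including itself. Since $|C|>H$, we can choose $t+1$ disjoint balls greedily.
\end{subproof}

Let $\cM$ be the family of the sets $M_{C'}$ over all classes $C'$ meeting the balls. It has at most $s$ members.
The next claim allows us to find the $D$-neighbors of a vertex without knowing its class.

\begin{claim}\label{cl:decode}
  If $x$ is at distance less than $k$ from a vertex $u\in C$, then $M_{C_x}$ is the unique set $M\in\cM$ minimizing $|N(x)\sd M|$.
\end{claim}

\begin{subproof}
  Let $M\in\cM$ differ from $M_{C_x}$. Then $N(x)\sd M=N_D(x)\sd Q$, where $Q=M\sd M_{C_x}$ is a non-empty union of classes.
  The vertex $x$ is $D$-adjacent to less than half of each class $C'\subseteq Q$. Indeed, either $x$ has no $D$-neighbor in $C'$, or
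  $C'$ meets $B(u)$, in which case $|C'|>4b\ge2|N_D(x)|$. Hence $|N(x)\sd M|>|N_D(x)|=|N(x)\sd M_{C_x}|$.
\end{subproof}

A \emph{guess} consists of one of the two cases, the number $k$, the vertices $u_0,\ldots,u_t$, and the family $\cM$.
For $x\in C'$ we have $M_{C'}=N_{G_0}(x)\sd N_R(x)\sd N_D(x)$. So each member of $\cM$ differs from a neighborhood in $G_0$
in at most $3b$ vertices. There are at most $n(n+1)^{3b}\le n^{4b}$ such sets, and they do not depend on $R$.
The correct guess therefore belongs to a fixed list of at most
$$
2L^2\cdot n^{t+1}\cdot n^{4bs}\le n^{3t}
$$
guesses.

\begin{claim}\label{cl:guess}
  Each fixed guess is correct with probability at most $2^{-tL/5}$.
\end{claim}

\begin{subproof}
  We explore $G$ using only the guess. Set $Y_h^0=\{u_h\}$ for $0\le h\le t$. Given the sets $Y_h^0,\ldots,Y_h^j$ for all $h$, where $j<k$,
  expose all pairs meeting these sets. For each $x\in Y_h^j$, let $M(x)$ be a set in $\cM$ minimizing $|N(x)\sd M|$,
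  with ties broken by a fixed rule. Define
  $$
  Y_h^{j+1}=\bigcup_{x\in Y_h^j}\big(N(x)\sd M(x)\big)\ \setminus\ \big(Y_h^0\cup\cdots\cup Y_h^j\big).
  $$
  Abort if the sets constructed so far are not all non-empty and pairwise disjoint, or if their total size exceeds $(t+1)s$.
  If the guess is correct, then $Y_h^j=X^j(u_h)$ for all $j\le k$ by Claim \ref{cl:decode}. In that event the exploration does not abort,
  and the sets $Y_0^j,\ldots,Y_t^j$ are balanced for each $j\le k$.

  In the case of fast growth, let $S$ be the union of all $Y_h^j$ with $j<k$. The sets $Y_h^k$ are determined once the pairs meeting $S$
  have been exposed, and no other pair has been exposed at that point. The guess can be correct only if these sets are pairwise disjoint, avoid $S$,
  have at least $b$ vertices each, and are balanced. Lemma \ref{lem:main} bounds the probability by $2^{-tL/5}$.

  In the case of slow growth, balance implies that for each $1\le j\le L^2$ the degree sums of $Y_0^j,\ldots,Y_t^j$ in $G$ have the same parity.
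  This event is determined by the pairs meeting the sets with superscript at most $j$. Condition on the pairs meeting the sets with superscript
  less than $j$, and suppose that the exploration has not aborted. Choose a vertex $x_h\in Y_h^j$ for each $1\le h\le t$, and let $W$ be the set of vertices
  outside all sets constructed so far, so that $|W|\ge n/2$. Expose the pairs meeting $Y_0^j\cup\cdots\cup Y_t^j$, leaving those in $\{x_1,\ldots,x_t\}\times W$ to the end.
  The event now prescribes the parity of the number of $R$-neighbors of each $x_h$ in $W$.
  These parities are independent, and by Lemma \ref{lem:basic} each is as prescribed with probability at most $1-1/(4L)$.
  Multiplying over all $j$, we obtain the bound $(1-1/(4L))^{tL^2}\le2^{-tL/5}$.
\end{subproof}

By Claims \ref{cl:degree} and \ref{cl:guess}, the width exceeds $H$ with probability at most
$$
n^22^{-L/5}+nL^{-L}+n^{3t}2^{-tL/5}.
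$$
Since $L\ge\log^2n$, this is at most $2^{-L/6}$ for large $n$. Theorem \ref{thm:width} is proved.

\section{From width to running time}\label{s:canon}

\subsection{Graphs with small color classes}

We use the following results of Babai on strings under a group action.

\begin{proposition}[Babai \cite{Babai16,Babai19}]\label{prop:babai}
  Suppose that we are given a list of generators of a permutation group $\Lambda$ on an ordered $m$-element set $\Omega$ and a string $x\in\{0,1\}^\Omega$.
  The following can be computed deterministically in time $2^{(\log m)^{O(1)}}$ times a polynomial in the input length.
  \begin{enumerate}[\bf 1.]
  \item
    Generators of the stabilizer of $x$ in $\Lambda$.
  \item
    An element $g\in\Lambda$ such that the string $x^g$ depends only on the given list and on the $\Lambda$-orbit of $x$.
  \end{enumerate}
\end{proposition}

Combining this with the classical method of processing one pair of color classes at a time \cite{FHL,BL} gives the next lemma.
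We include the short proof.

\begin{lemma}\label{lem:small}
  A vertex-colored graph with at most $n$ vertices, in which loops are allowed and each color occurs at most $w$ times,
  can be canonized in time $n^{O(1)}2^{(\log w)^{O(1)}}$.
\end{lemma}

\begin{proof}
  Number the vertices so that the color classes are consecutive intervals in the order of the colors.
  Let $\Lambda_0$ be the product of the symmetric groups on these intervals, with a standard list of generators.
  Let $\Omega_1,\ldots,\Omega_r$ be all the products $C\times C'$ of color classes, in lexicographic order. Each has at most $w^2$ elements.

  In step $i$, let $x_i$ be the restriction of the current adjacency matrix to $\Omega_i$. Apply Part 2 of Proposition \ref{prop:babai}
  to $x_i$ and the action of $\Lambda_{i-1}$ on $\Omega_i$. Lift the resulting permutation to an element of $\Lambda_{i-1}$, and relabel the graph by it.
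  Then apply Part 1 to the new string $x_i$, and let $\Lambda_i\le\Lambda_{i-1}$ be the preimage of its stabilizer.
  Lifts and preimages, with generating sets of polynomial size, are computable deterministically in polynomial time \cite{Seress}.

  Consider two isomorphic inputs. By induction on $i$, after step $i$ the two runs have the same list of generators for $\Lambda_i$,
  their current graphs agree on $\Omega_1,\ldots,\Omega_i$, and one graph is obtained from the other by an element of $\Lambda_i$.
  After step $r$ the two graphs are therefore equal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: Part 1}

Steps 1 and 2 of Algorithm S are executed at most $n$ times and take polynomial time. They produce an isomorphism-invariant ordered partition.
Thus, isomorphic inputs have isomorphic colored graphs $D$ and the same pairs of colors $C,C'$ with $C'\subseteq M_C$.
Steps 3 and 4 bring the colored graph $D$ into a canonical form. Since $G$ is recovered from these data by \eqref{eq:D},
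the output is canonical on every input. By Lemma \ref{lem:small}, there is a constant $c_1\ge1$ such that the running time on a graph of width $w$ is
\begin{equation}\label{eq:time}
  O\big(n^{c_1}2^{(\log w)^{c_1}}\big).
\end{equation}

Apply Theorem \ref{thm:width} with $L'=\max\{L,(\log n)^{c_1+1}\}$ in place of $L$. As the width is always at most $n$, the expected running time is
$$
O(n^{c_1})\cdot\Big(2^{O((\log L')^{4c_1})}+2^{-L'/6}\,2^{(\log n)^{c_1}}\Big).
$$
The second summand tends to 0. The first is $2^{O((\log L)^{4c_1})}$ if $L'=L$, and it is $n^{o(1)}$ otherwise.
Part 1 follows with $c=4c_1+1$.

\begin{proof}[Proof of Corollary \ref{cor:poly}]
  For Part 1, take $\delta=1/c$ and $L=2^{(\log n)^\delta}$.
  Part 2 follows from it when $p\ge1/(2n)$. For smaller $p$, the probability that $G(n,p)$ has a component with more than $m$ vertices
  is at most $ne^{-\Omega(m)}$; see \cite[Section~5.2]{JLR}.
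  If $C'\subseteq M_C$, then any two vertices of $C$ have a common neighbor and every vertex of $C'$ has a neighbor in $C$,
  so $C\cup C'$ lies in a single component of $G$. Hence every component of $D$ lies in a component of $G$.
  The width is therefore at most $m=(\log n)^{c_1+1}$, except with probability $ne^{-\Omega(m)}$, and \eqref{eq:time} gives polynomial expected time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: Part 2}

Let $F$ and $F'$ be graphs on $[m]$, where $m\le L/2$, and let $p=1/(nL)$. Let $G_0$ consist of $F$ and $n-m$ isolated vertices.
With probability at least $1-mnp\ge1/2$, no flipped pair meets $[m]$. Conditionally on this event, $G_0\oplus G(n,p)$ is the disjoint union
$F\sqcup R$, where $R$ is distributed as $G(n-m,p)$. So the expected running time of the given algorithm on $F\sqcup R$ is at most $2\tau(n,L)$.
The same is true for $F'\sqcup R$.

To test $F$ and $F'$ for isomorphism, sample $R$ once, canonize $F\sqcup R$ and $F'\sqcup R$, and compare the outputs.
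By the uniqueness of the decomposition into connected components, these two graphs are isomorphic if and only if $F$ and $F'$ are.
Hence the answer is always correct, and the expected time is at most $4\tau(n,L)+n^{O(1)}$.

\end{document}
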